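\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Int}{int}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

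\begin{document}

\title[Existence of non-K\"ahler Calabi--Yau metrics]{Existence of non-K\"ahler Calabi--Yau metrics on torus bundles over Fano orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence of Bismut--Hermitian--Einstein metrics, the pluriclosed analogue of Calabi--Yau metrics, on holomorphic torus bundles over Fano orbifolds. To such a bundle and a flat metric on its fiber we attach a convex set of cohomology classes, defined by a Moser--Trudinger inequality. If the first Chern class of the base is an interior point of this set, the pluriclosed flow converges to a Bismut--Hermitian--Einstein metric from every invariant initial metric with the given fiber. If it lies outside the set, there is no invariant solution with that fiber. As applications, we obtain solutions on torus bundles over all del Pezzo surfaces of degree one and two, and on branched covers of compact Lie groups.
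\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact complex manifold of complex dimension $n$. A Hermitian form $\Omega$ with $\partial\db\Omega=0$ is called pluriclosed. The pluriclosed flow of Streets and Tian \cite{ST1,ST2} deforms such a form by its Bismut Ricci form,
\begin{align*}
\frac{\partial}{\partial t}\Omega=-\rho_B^{1,1}.
\end{align*}
A pluriclosed metric with $\rho_B=0$ is called \emph{Bismut--Hermitian--Einstein} (BHE). These metrics are steady generalized Ricci solitons, and the K\"ahler ones are the Calabi--Yau metrics. On a K\"ahler manifold with $c_1=0$ they exist by Yau's theorem \cite{Yau}. There the flow finds them, as shown by Cao \cite{Cao} for K\"ahler initial data and recently by Streets \cite{S26} for pluriclosed initial data.

On non-K\"ahler manifolds, the convergence theorems start from a given solution. Garcia-Fernandez, Jordan and Streets \cite{GJS} proved global convergence on Bismut-flat manifolds. Lee \cite{Lee} proved that, when $c_1=0$, steady pluriclosed solitons are dynamically stable in their Aeppli class. This leaves the question of when a solution exists. The condition $c_1=0$ is not enough: there are obstructions from slope stability \cite{GJS} and from automorphism groups \cite{ALL}. The compact examples known to us are either local products of Bismut-flat and K\"ahler Ricci-flat spaces, or come from an ansatz with a large symmetry group, namely the orthotoric threefolds of Apostolov, Lahdili and Lee \cite{ALL} and the cohomogeneity one threefolds of Podest\`a and Raffero \cite{PR}. A link with a stability condition is suggested in \cite{ALL}, but we know of no general existence theorem. In this work we prove one.

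Every compact non-K\"ahler BHE manifold carries two commuting holomorphic Killing fields of constant length \cite{GJS,ABLS}, so torus bundles are the natural place to look. We work in the following setting.

\smallskip
\noindent\textbf{Standing assumption.} A compact complex torus $\TT$ of dimension $k\geq1$ acts holomorphically, effectively and with finite stabilizers on the connected manifold $M$. The quotient $X=M/\TT$ is a Fano orbifold of dimension $m=n-k$. Moreover $b_1(M)=0$, and $c_1(M)=0$ in $H^2(M,\mathbb R)$.
\smallskip

Let $\ft$ be the real Lie algebra of $\TT$. An invariant pluriclosed metric restricts to the same inner product $q=\langle\cdot,\cdot\rangle$ on $\ft$ along every orbit (Lemma \ref{inv}). We call $q$ its \emph{fiber metric}. Let $F_0$ be a closed $\ft$-valued $(1,1)$-form on $X$ representing the curvature class of $M\to X$. There is a unique $z\in\ft$ such that
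\begin{align*}
\langle z,[F_0]\rangle=2\pi c_1(X).
\end{align*}
For a map $u$ to a Euclidean space we write $\cE(u)=\sum_j i\partial u^j\wedge\db u^j$ in an orthonormal basis. Fix a volume form $\nu$ on $X$ and define
\begin{align*}
\cP_q&=\Big\{\varphi\in C^\infty(X,\ft):\ \langle\varphi,F_0\rangle-\tfrac12\cE(\varphi)+(db)^{1,1}\geq0\ \text{ for some real $1$-form $b$ on $X$}\Big\},\\
\cB_q&=\Big\{w\in\ft:\ \sup_{\varphi\in\cP_q}\int_Xe^{-\langle w,\varphi\rangle}\,\nu<\infty\Big\}.
\end{align*}
The set $\cB_q$ is convex and does not depend on $F_0$ or $\nu$. The map $w\mapsto\langle w,[F_0]\rangle/2\pi$ identifies it with a set of classes on $X$, and sends $z$ to $c_1(X)$. Our main result is the following.

\begin{theorem}\label{main}
Let $q$ be the fiber metric of some invariant pluriclosed metric on $M$.
\begin{enumerate}
\item Suppose that $z$ is an interior point of $\cB_q$. Then, for every invariant pluriclosed metric $\Omega_0$ with fiber metric $q$, the pluriclosed flow starting at $\Omega_0$ exists for all time and converges smoothly to a BHE metric in the Aeppli class of $\Omega_0$.
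\item Conversely, if $M$ admits an invariant BHE metric with fiber metric $q$, then $z\in\cB_q$.
\end{enumerate}
\end{theorem}

Thus the set $\cB_q$ decides the existence problem, in all Aeppli classes at once, unless $z$ lies on its boundary. No symmetry of $X$ is assumed. We do not decide the boundary case, which does occur (Example \ref{unstable}). The theorem is the counterpart of the analytic criteria for K\"ahler--Einstein metrics on Fano manifolds \cite{Tian87,Tian97}. Part (2) says that a BHE metric implies a vector-valued Moser--Trudinger inequality. For scalar functions on $\mathbb P^1$, the inequality in question is Moser's, with its sharp constant.

The criterion can be checked by algebraic geometry. Let $X$ be a smooth del Pezzo surface of degree $d=c_1^2$, and let $A$ be a real multiple of an integral class with
\begin{align}\label{Acond}
A\cdot c_1=0,\qquad A^2=-d .
\end{align}
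The classes $c_1$ and $A$ define a simply connected pluriclosed threefold $M_A$, which is a principal elliptic bundle over $X$. In Proposition \ref{deltacrit} we show that the hypothesis of Theorem \ref{main}(1) holds when the stability threshold $\delta(X)$ of Fujita and Odaka \cite{FO} exceeds an explicit number. This gives the next result.

\begin{theorem}\label{dP}
Suppose that $d=1$, or that $d=2$ and $(A\cdot\ell)^2\leq2$ for every line $\ell\subset X$. Then the pluriclosed flow on $M_A$ converges to a BHE metric from every invariant pluriclosed metric. In particular, the manifolds
\begin{align*}
7(S^2\times S^4)\,\#\,8(S^3\times S^3)\quad\text{and}\quad 6(S^2\times S^4)\,\#\,7(S^3\times S^3)
\end{align*}
carry BHE structures.
\end{theorem}

Each surface of degree one or two has infinitely many such classes $A$. Grantcharov, Grantcharov and Poon \cite{GGP} constructed on these connected sums both pluriclosed metrics and metrics with $\rho_B=0$. Here one metric has both properties. As far as we know, these are the first BHE threefolds which are regular in the sense of \cite{ALL} and are not Bismut-flat. Their bases have finite automorphism groups and vary in moduli.

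In higher dimensions we combine the two parts of Theorem \ref{main}. Let $\mathsf G$ be a compact simply connected Lie group of even rank, with a bi-invariant metric and a compatible left-invariant (Samelson) complex structure. It fibers over its flag manifold $Y$, and $-K_Y=2\mathcal L$ with $\mathcal L$ very ample.

\begin{theorem}\label{cover}
Let $D_j\in|d_j\mathcal L|$, $1\leq j\leq r$, be smooth divisors with simple normal crossings, and let $m_j\geq2$ be integers such that
\begin{align}\label{gamma}
0<\gamma:=1-\frac12\sum_jd_j\Big(1-\frac1{m_j}\Big)<\frac1{\max_jm_j}.
\end{align}
Then the $\prod_j\mathbb Z_{m_j}$-cover of $\mathsf G$ branched to order $m_j$ along the preimage of $D_j$ admits a BHE metric.
\end{theorem}

For example, one can take three divisors in $|\mathcal L|$ with multiplicities $(2,2,l)$ for any $l\geq2$, or one divisor in $|3\mathcal L|$ with multiplicity $2$.

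Let us describe the proof and its sources. We write the metrics in an Aeppli class as $\Omega_0+(da)^{1,1}$. The vertical part of the $1$-form $a$ is a map $\varphi:X\to\ft$, which lies in $\cP_q$ up to a fixed constant. The flow is the gradient flow of a weighted version $\cM$ of the dilaton functional of \cite{GRST}. The hypothesis $z\in\Int\cB_q$ makes $\cM$ decay exponentially in the average $c\in\ft$ of $\varphi$, so $c$ stays bounded along the flow. The main estimate, Theorem \ref{uniform}, says that a bound for this single vector controls the whole solution.

The Schwarz lemma for generalized metrics and the higher regularity that we use are due to \cite{S16,JS,GJS}. The Bochner formula of Section 3 is a version of an identity of Streets for $(1,0)$-forms \cite{S16,S26}, and a parabolic counterpart of the commutator formulas in \cite{Lee}. The evolution of our weighted measure is an instance of the formulas in \cite{S23}. Gaussian integrability for functions with $\cE(u)$ dominated by a closed positive current is due to Dinh, Marinescu and Vu \cite{DMV}. On K\"ahler manifolds, Streets \cite{S26} proves a Gaussian bound for a potential of the flow, using K\"ahler forms with a logarithmic pole, and combines it with the Schwarz lemma. We follow the same plan. His argument rests on a maximum principle for a torsion potential, which requires a K\"ahler background. In its place we use the constraint defining $\cP_q$ and a log-Harnack inequality in the style of Wang \cite{Wang}.

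The paper is organized in the following way. Section 2 collects the facts we need on invariant metrics and generalized metrics. Section 3 treats the functional $\cM$ and the linearized flow. Section 4 proves the integral estimates and the coercivity of $\cM$. Section 5 contains the estimates along the flow and the proof of Theorem \ref{main}. Section 6 proves Theorems \ref{dP} and \ref{cover}.

\section{Preliminary}

\subsection{Notation}
We use the following conventions.
\begin{itemize}
\item The Riemannian metric of $\Omega$ is $g$. On $1$-forms $J\alpha=-\alpha\circ J$, so $dJdu=2\ddb u$. Traces are normalized by $\tr_\Omega\Omega=n$, so $\tr_\Omega(\alpha\wedge J\alpha')=g(\alpha,\alpha')$.
\item The Chern Laplacian is $\Delta=\tr_\Omega\ddb$, and $\Box=\partial_t-\Delta$.
\item The Lee form is defined by $d\Omega^{n-1}=\vartheta_\Omega\wedge\Omega^{n-1}$. The Bismut Ricci form is
\begin{align}\label{rhoB}
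\rho_B=-\ddb\log\det(g_{j\bar l})+dJ\vartheta_\Omega .
\end{align}
\item Forms on $X$ are smooth in the orbifold sense and are identified with basic forms on $M$. We fix a K\"ahler form $\kappa\in2\pi c_1(X)$ and write $\kappa_v=\kappa+\ddb v$ and $\mathsf V=\int_X\kappa^m$.
\item The volume form $\nu$ has mass one. If $\sigma$ is another one, $\Ent(\sigma)=\int_X\log(\sigma/\nu)\,\sigma\geq0$. By Jensen's inequality,
\begin{align}\label{Jensen}
\int_Xu\,\sigma\leq\Ent(\sigma)+\log\int_Xe^u\,\nu,
\end{align}
with equality when $\sigma$ is proportional to $e^u\nu$.
\end{itemize}
Hodge theory, the Sobolev inequalities and the Calder\'on--Zygmund estimates hold on compact orbifolds. So do the following two results \cite{Yau,Tian87,EK,DK}. Every volume form $\sigma$ of mass one equals $\kappa_v^m/\mathsf V$ for some K\"ahler form $\kappa_v$. There are $\epsilon,C>0$ such that $\int_Xe^{-\epsilon v}\nu\leq C$ whenever $\kappa_v>0$ and $\sup v=0$.

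\subsection{Invariant pluriclosed metrics}
Let $I$ be the complex structure of $\ft$. An invariant Hermitian metric $\Omega$ determines a connection form $\eta\in\Omega^1(M,\ft)$, whose kernel is orthogonal to the orbits. Its curvature is $F=d\eta$.

\begin{lemma}\label{inv}
Let $\Omega$ be an invariant pluriclosed metric. Then the induced inner product $q$ on $\ft$ is constant, and $F$ has type $(1,1)$. In an orthonormal basis of $\ft$ with $Ie_{2j-1}=e_{2j}$,
\begin{align}\label{split}
\Omega=\omega+\frac i2\sum_{j=1}^k\theta^j\wedge\overline{\theta^j},\qquad\theta^j=\eta^{2j-1}+i\eta^{2j},\qquad 2\ddb\omega=\langle F\wedge F\rangle,
\end{align}
where $\omega$ is a Hermitian form on $X$. The map $w\mapsto\langle w,[F]\rangle$ from $\ft$ to $H^2(X,\mathbb R)$ is injective, and its image contains $c_1(X)$.
\end{lemma}
\begin{proof}
Let $Z,Z'$ be holomorphic fundamental vector fields. On invariant forms, $\iota_Z$ and $\iota_{\overline Z}$ anticommute with $\partial$ and $\db$. Hence $\Omega(Z,\overline{Z'})$ is pluriharmonic, and so constant. Each $\theta^j$ has the form $\iota_{\overline Z}\Omega$, so $\partial\db\theta^j=0$. Thus $\partial\theta^j$ is a holomorphic $2$-form on $X$, which vanishes since $X$ is Fano. Therefore $F$ has type $(1,1)$, and the last equation in (\ref{split}) is equivalent to $\partial\db\Omega=0$.

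If $\langle w,F\rangle=db$ on $X$, then $\langle w,\eta\rangle-b$ is closed. Since $b_1(M)=0$, it is the differential of an invariant function, and so $w=0$. Since $c_1(M)=0$, we have $\kappa=d(\langle\varphi,\eta\rangle+b)$ for some $\varphi:X\to\ft$ and some $1$-form $b$ on $X$. Contracting with the fundamental fields shows that $\varphi$ is constant, so $[\kappa]=\langle\varphi,[F]\rangle$.
\end{proof}

\begin{lemma}\label{indep}
For every real $(1,1)$-form $\chi$ on $X$ there is a number $N$ such that
\begin{align*}
\chi+\langle\varphi,F_0\rangle-\tfrac12\cE(\varphi)+(db)^{1,1}\geq0\quad\Longrightarrow\quad\varphi+Nz\in\cP_q.
\end{align*}
The set $\cB_q$ is convex and independent of $F_0$ and $\nu$. The supremum in its definition is locally bounded on $\Int\cB_q$.
\end{lemma}
\begin{proof}
The form $\langle z,F_0\rangle-\kappa$ is exact, so any $N$ with $N\kappa\geq\chi$ works. If $F_0'=F_0+\ddb u$, then
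\begin{align*}
\langle\varphi-u,F_0'\rangle-\tfrac12\cE(\varphi-u)=\langle\varphi,F_0\rangle-\tfrac12\cE(\varphi)+\tfrac12\big(d\langle\varphi,Jdu\rangle\big)^{1,1}-\langle u,F_0'\rangle-\tfrac12\cE(u).
\end{align*}
So each of the two sets $\cP_q$ is contained in a translate of the other, and they define the same $\cB_q$. Independence of $\nu$ is clear. By H\"older's inequality the logarithm of the supremum is a convex function of $w$, which gives the remaining claims.
\end{proof}

Until the end of Section 5 we fix an invariant pluriclosed metric $\Omega_0$, with data $q,\omega_0,\eta_0$ and $F_0=d\eta_0$. We choose $\nu$ with Ricci form $\langle z,F_0\rangle$. An invariant real $1$-form on $M$ can be written as $a=\langle\varphi,\eta_0\rangle+b$, where $\varphi:X\to\ft$ and $b$ is a $1$-form on $X$. We call $\varphi$ the \emph{vertical part} of $a$, and set
\begin{align*}
\Omega_a=\Omega_0+(da)^{1,1},\qquad\cA=\{a:\Omega_a>0\},\qquad c(a)=\int_X\varphi\,\nu\in\ft.
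\end{align*}
The set $\cA$ is convex. The metrics $\Omega_a$ have fiber metric $q$ and lie in the Aeppli class of $\Omega_0$. Completing the square in (\ref{split}) gives $\theta^j=\theta_0^j-i\partial(\varphi^{2j-1}+i\varphi^{2j})$, so the data of $\Omega_a$ are
\begin{align}
\eta&=\eta_0+\tfrac12Jd\varphi-\tfrac12d(I\varphi),\qquad F=F_0+\ddb\varphi,\label{eta}\\
\omega&=\omega_0+\langle\varphi,F_0\rangle-\tfrac12\cE(\varphi)+(db')^{1,1},\qquad b'=b-\tfrac12\sum_j\varphi^{2j-1}d\varphi^{2j}.\label{omega}
\end{align}
We have $a\in\cA$ if and only if $\omega>0$. In particular, every element of $\cP_q$ is the vertical part of some $a\in\cA$. Conversely, there is a fixed $N$ such that $\varphi+Nz\in\cP_q$ for all $a\in\cA$.

\subsection{Generalized metrics and pluriclosed flow}
Let $\nabla$ be the Chern connection, with $\Gamma_{jp}^r=g^{r\bar s}\partial_jg_{p\bar s}$, torsion $T_{jp}^r=\Gamma_{jp}^r-\Gamma_{pj}^r$ and curvature $R$. By \cite{ST1,ST2}, the pluriclosed flow is the strictly parabolic system which reads, in a unitary frame,
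\begin{align}\label{SQ}
\partial_tg_{j\bar l}=-S_{j\bar l}+Q_{j\bar l},\qquad S_{j\bar l}=R_{p\bar pj\bar l},\qquad Q_{j\bar l}=T_{jp}^r\overline{T_{lp}^r}.
\end{align}
Solutions exist for a short time, are unique, and depend smoothly on the initial data. In particular they preserve symmetries.

Let $\mathcal Q=T^{1,0}\oplus\Lambda^{1,0}$ be the holomorphic Courant algebroid of $\Omega_0$. Its Dolbeault operator differs from that of the direct sum by a constant multiple of the map $Z+\zeta\mapsto\iota_Z\partial\Omega_0$. A metric $\Omega$ and a $(2,0)$-form $\beta$ define the \emph{generalized metric}
\begin{align}\label{G}
|Z+\zeta|_G^2=|Z|_g^2+|\zeta+i\iota_Z\beta|_g^2 .
\end{align}
We write $R^G$ for its Chern curvature and $G_0$ for the generalized metric of $(\Omega_0,0)$.

\begin{theorem}[\cite{GJS} Section 5, \cite{JS}, \cite{S16}]\label{known}
Let $(\Omega_t,\beta_t)$, $0\leq t<t_*\leq\infty$, satisfy $\partial_t\Omega=-\rho_B^{1,1}$, $\partial_t\beta=-\rho_B^{2,0}$ and $\partial\Omega_t+d\beta_t=\partial\Omega_0$.
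\begin{enumerate}
\item The generalized metrics satisfy $G^{-1}\partial_tG=-i\tr_\Omega R^G$.
\item If the metrics $G_t$ are uniformly equivalent to $G_0$ on $[0,t_*)$, then $\Omega_t$ is bounded in $C^\infty$ on $[0,t_*)$. If moreover $t_*<\infty$, the flow extends past $t_*$.
\end{enumerate}
\end{theorem}

\section{Variations of the Dilaton Functional}

In this section we write the flow as a gradient flow on $\cA$ and study its linearization.

\subsection{First variation}

\begin{defn}
For $a\in\cA$, let $D=\omega^m/\nu$ and $f=\frac12(\log D+\langle z,\varphi\rangle)$. The \emph{weighted dilaton functional} is
\begin{align*}
\cM(a)=\int_X\mu,\qquad\mu=e^{-f}\omega^m=D^{1/2}e^{-\langle z,\varphi\rangle/2}\,\nu .
\end{align*}
We also define an invariant $1$-form on $M$ by
\begin{align}\label{V}
V(a)=\langle\tr_\omega F-z,\eta\rangle+J(df-\vartheta_\omega).
\end{align}
\end{defn}

Neither $\cM$ nor $V$ changes when an exact form is added to $a$. Below, $\alpha(z)$ is the value of a $1$-form $\alpha$ on the fundamental field of $z$.

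\begin{lemma}\label{first}
We have $dV=-\rho_B(\Omega_a)$. For every invariant $1$-form $\alpha$,
\begin{align}\label{IBP}
2\,d\cM_a(\alpha)=\int_X\big(\tr_\Omega d\alpha-\alpha(z)\big)\mu=\int_Xg(\alpha,V)\,\mu .
\end{align}
The metric $\Omega_a$ is BHE if and only if $V(a)=0$.
\end{lemma}
\begin{proof}
From (\ref{split}) we get $\vartheta_\Omega=\vartheta_\omega+J\langle\tr_\omega F,\eta\rangle$. Together with (\ref{eta}), this gives
\begin{align}\label{V2}
V=-J\vartheta_\Omega+\tfrac12Jd\log D-\langle z,\eta_0\rangle+\tfrac12d\langle z,I\varphi\rangle .
\end{align}
The form $d\langle z,\eta_0\rangle$ is the Ricci form of $\nu$. Since $q$ is constant, $\Omega$ and $\omega$ have the same Chern Ricci form. So $dV=-\rho_B$ by (\ref{rhoB}).

The variation of $\log D$ equals that of $\log\Omega^n$, which is $\tr_\Omega d\alpha$. This gives the first equality in (\ref{IBP}). Write $\alpha=\langle u,\eta\rangle+\alpha'$ with $\alpha'$ basic. Then
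\begin{align*}
\tr_\Omega d\alpha-\alpha(z)=\langle u,\tr_\omega F-z\rangle+\tr_\omega d\alpha',
\end{align*}
and Stokes' theorem gives
\begin{align*}
\int_X(\tr_\omega d\alpha')\,\mu=m\int_X\alpha'\wedge(\vartheta_\omega-df)\wedge e^{-f}\omega^{m-1}=\int_Xg\big(\alpha',J(df-\vartheta_\omega)\big)\mu .
\end{align*}
This proves (\ref{IBP}). If $\rho_B=0$, then $V$ is the differential of an invariant function, since $b_1(M)=0$. Taking $\alpha=V$ in (\ref{IBP}) shows that $V=0$.
\end{proof}

The sum of the first three terms in (\ref{V2}) is an invariant primitive of $-\rho_B$ for every invariant pluriclosed metric. By integrating it in time and then adding an exact form, we see that the pluriclosed flow starting at $\Omega_a$ has the form $\Omega_{a_t}$, where
\begin{align}\label{flow}
\partial_ta_t=V(a_t).
\end{align}
Theorem \ref{known} applies to it with $\beta_t=(da_t)^{2,0}$.

\subsection{The linearized flow}
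We identify a real $1$-form $\alpha$ with the $(1,0)$-form $\xi$ such that $\alpha=J(\xi+\overline\xi)$. Then $|\alpha|^2=2|\xi|^2$, and $du$ corresponds to $i\partial u$. Writing $\xi_{\bar p}=\overline{\xi_p}$, we define a real linear operator $L$ in a unitary frame by
\begin{align*}
(L\xi)_j=\nabla_p\nabla_{\bar p}\xi_j+T_{jp}^r\nabla_r\xi_{\bar p}.
\end{align*}

\begin{lemma}\label{linear}
The variation of $V$ in the direction of a $1$-form $\alpha$ with vertical part $\dot\varphi$ is
\begin{align}\label{dV}
\dot V=L\alpha+\tfrac12d\big(\langle z,I\dot\varphi\rangle-\tr_\Omega dJ\alpha\big).
\end{align}
The last term vanishes when $\alpha=V$. Moreover, $L(du)=d\Delta u$ for every function $u$ on $X$.
\end{lemma}
\begin{proof}
We have $\vartheta_\Omega^{1,0}=T_{jp}^p\,dz^j$. So the first three terms of (\ref{V2}) correspond to $\Gamma_{pj}^p-\frac12\partial_j\log\det g$, up to a term independent of $a$. The metric varies by $\dot g_{j\bar l}=\nabla_{\bar l}\xi_j+\nabla_j\xi_{\bar l}$. Put $\Xi=\nabla_p\xi_{\bar p}$. Since $\nabla_p\nabla_j\xi_{\bar l}-\nabla_j\nabla_p\xi_{\bar l}=T_{jp}^r\nabla_r\xi_{\bar l}$, the variation of these terms is
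\begin{align*}
\nabla_p\dot g_{j\bar p}-\tfrac12\partial_j(\Xi+\overline\Xi)=(L\xi)_j+i\partial_j\operatorname{Im}\Xi .
\end{align*}
As $\tr_\Omega dJ\alpha=-2\operatorname{Im}\Xi$, we obtain (\ref{dV}). Taking $\alpha=du$, for which $\dot V=0$, gives $L(du)=d\Delta u$.

If $\alpha=V$, then $\dot\varphi=\tr_\omega F-z$ and $JV=\langle I\dot\varphi,\eta\rangle+\vartheta_\omega-df$. Differentiating the definition of the Lee form gives $\tr_\omega d\vartheta_\omega=0$. Hence $\tr_\Omega dJV=\langle I\dot\varphi,\tr_\omega F\rangle=\langle I\dot\varphi,z\rangle$.
\end{proof}

\begin{lemma}\label{Bochner}
If $\partial_t\alpha=L\alpha$ along the pluriclosed flow, then $\Box|\alpha|^2\leq0$.
\end{lemma}
\begin{proof}
By (\ref{SQ}) and the commutation formula for $\nabla_p$ and $\nabla_{\bar p}$,
\begin{align*}
\partial_t|\xi|^2&=2\operatorname{Re}\big(\xi_{\bar j}(L\xi)_j\big)+(S-Q)_{j\bar l}\,\xi_{\bar j}\xi_l,\\
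\Delta|\xi|^2&=2\operatorname{Re}\big(\xi_{\bar j}\nabla_p\nabla_{\bar p}\xi_j\big)+S_{j\bar l}\,\xi_{\bar j}\xi_l+\sum_{p,r}\big(|\nabla_r\xi_p|^2+|\nabla_{\bar r}\xi_p|^2\big).
\end{align*}
Subtracting, we get
\[
\Box|\xi|^2=-\sum_{p,r}|\nabla_r\xi_p|^2-\sum_{p,r}\big|\nabla_{\bar r}\xi_p-T_{jp}^r\xi_{\bar j}\big|^2.\qedhere
\]
\end{proof}

\subsection{Monotonicity formulas}
Let $P_{t_0,t}$ be the solution operator of $\Box u=0$ from time $t_0$ to time $t$. It preserves invariant functions. Let $d_t$ be the distance on $X$ at time $t$, that is, the distance between orbits in $M$.

\begin{proposition}\label{mono}
The following hold along \eqref{flow}, as long as the solutions exist.
\begin{enumerate}
\item The quantity $\sup|V|$ is nonincreasing.
\item For every time-dependent function $u$ on $X$,
\begin{align*}
\frac d{dt}\int_Xu\,\mu=\int_X\Big(\Box u+\frac12|V|^2u\Big)\mu .
\end{align*}
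In particular $\frac d{dt}\cM=\frac12\int_X|V|^2\mu$.
\item Let $a_t^s$, $0\leq s\leq1$, be a smooth family of solutions with $|\partial_sa^s|\leq B$ at $t=0$. Then there are functions $u_t^s$ on $X$ with $|\partial_sa_t^s+du_t^s|\leq B$ for all $t$. Here the norms are those of the metric of $a_t^s$. In particular $|\partial_s\varphi_t^s|\leq B$.
\item For every positive function $u$ on $X$ and all $x,y\in X$,
\begin{align*}
P_{t_0,t}(\log u)(x)\leq\log(P_{t_0,t}u)(y)+\frac{d_t(x,y)^2}{2(t-t_0)} .
\end{align*}
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Lemma \ref{linear} gives $\partial_tV=LV$. Apply Lemma \ref{Bochner} and the maximum principle.

(2) We have $2\partial_t\log\mu=\tr_\Omega dV-V(z)$. Take $\alpha=uV+Jdu$ in (\ref{IBP}). Since $\tr_\Omega(du\wedge V)=g(Jdu,V)$, we obtain $\int_X(2u\,\partial_t\log\mu+2\Delta u)\mu=\int_Xu|V|^2\mu$, which is the claim.

(3) By (\ref{dV}), the form $\alpha=\partial_sa$ satisfies $\partial_t\alpha=L\alpha+dv$ for a function $v$ on $X$. Solve $\Box u=-v$ with $u=0$ at $t=0$. Then Lemma \ref{Bochner} applies to $\alpha+du$. The vertical part of this form is $\partial_s\varphi$.

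(4) If $\Box v=0$, then $\partial_tdv=L(dv)$. So Lemma \ref{Bochner} gives the gradient estimate $|dP_{r,t}v|^2\leq P_{r,t}|dv|^2$. Put $u_r=P_{t_0,r}u$, so that $\Box\log u_r=\frac12|d\log u_r|^2$. Let $x_r$, $t_0\leq r\leq t$, be a path from $x$ to $y$ with constant speed $l=d_t(x,y)/(t-t_0)$ for the metric at time $t$. With $e=(P_{r,t}|d\log u_r|^2)(x_r)$, we have
\begin{align*}
\frac d{dr}\big(P_{r,t}\log u_r\big)(x_r)\geq\frac e2-l\sqrt e\geq-\frac{l^2}2 .
\end{align*}
Integrating from $t_0$ to $t$ finishes the proof.
\end{proof}

\section{Coercivity of the Dilaton Functional}

The estimates in this section hold on all of $\cA$ and do not involve the flow. The positive constants $C$ and $\epsilon$ are independent of $a$.

\subsection{Integral estimates}
Let $\Theta\geq0$ be a closed $(m-1,m-1)$-form on $X$. By (\ref{omega}) and Stokes' theorem,
\begin{align}\label{basic}
\int_X\Big(\omega+\frac12\cE(\varphi)\Big)\wedge\Theta=\int_X\big(\omega_0+\langle\varphi,F_0\rangle\big)\wedge\Theta\leq C\int_X(1+|\varphi|)\,\kappa\wedge\Theta .
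\end{align}
Each estimate below comes from a choice of $\Theta$.

\begin{lemma}\label{Gauss}
Let $K\geq1$, and let $u:X\to\mathbb R^l$ be smooth with $\int_Xu\,\nu=0$. Suppose that
\begin{align*}
\int_X\cE(u)\wedge\Theta\leq C_0\int_X(K+|u|)\,\kappa\wedge\Theta
\end{align*}
for all closed $\Theta\geq0$. Then
\begin{align*}
\|u\|_{W^{1,2}}^2\leq CK,\qquad\int_Xe^{\epsilon|u|^2/K}\,\nu\leq C,
\end{align*}
where $C$ and $\epsilon$ depend only on $C_0$, $l$ and the background data.
\end{lemma}
\begin{proof}
The choice $\Theta=\kappa^{m-1}$ and the Poincar\'e inequality give the first estimate. Put $K'=K+\|u\|_{L^{2m}}$. Choose finitely many orbifold charts $B_5/\Gamma\subset X$, where $B_r\subset\mathbb C^m$ is the ball of radius $r$ and $\Gamma$ is a finite unitary group, such that the sets $B_1/\Gamma$ cover $X$. Fix one chart, with coordinate $\zeta$, and a radial cutoff function $\chi$ supported in $B_5$ and equal to $1$ on $B_4$. For $x\in B_1$ and $0<\delta<1$, let
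\begin{align*}
\kappa'=C_1\kappa+\ddb\Big(\chi\sum_{\gamma\in\Gamma}\log\big(|\zeta-\gamma x|^2+\delta\big)\Big).
\end{align*}
This is a K\"ahler form on $X$ if $C_1$ is large, independently of $x$ and $\delta$. On $B_4$ it dominates $\ddb\log(|\zeta-x|^2+\delta)$. The density of $\kappa\wedge\kappa'^{\,m-1}$ is at most $C\sum_\gamma|\zeta-\gamma x|^{2-2m}$ in the chart and is bounded elsewhere, so it is bounded in $L^{2m/(2m-1)}$. We take $\Theta=\kappa'^{\,m-1}$ and let $\delta\to0$. By H\"older's inequality and Fatou's lemma,
\begin{align*}
\int_{B_4}\cE(u)\wedge\big(\ddb\log|\zeta-x|^2\big)^{m-1}\leq CK'.
\end{align*}
Up to a constant factor, the left side is the average, over the complex lines $\ell$ through $x$, of the Dirichlet energy of $u$ on the disc $\ell\cap B_4$. The average of $\int_{\ell\cap(B_4\setminus B_2)}|u|^2$ is at most $C\|u\|_{L^2}^2\leq CK$. By the Poincar\'e inequality on discs, the average of $\|u\|^2_{W^{1,2}(\ell\cap B_4)}$ is at most $C_2K'$, where $C_2$ does not depend on $x$.

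Call a line $\ell$ meeting $B_1$ \emph{good} if $\|u\|^2_{W^{1,2}(\ell\cap B_4)}\leq2C_2K'$. At least half of the lines through each point of $B_1$ are good. On a good line, Trudinger's inequality in two real variables gives $\int_{\ell\cap B_4}e^{\epsilon|u|^2/K'}\leq C$. Let $\ell(x,e)$ be the line through $x$ with direction $e\in\mathbb P^{m-1}$, and let $de$ be the invariant probability measure. Then
\begin{align*}
\int_{B_1}e^{\epsilon|u|^2/K'}dx\leq2\int_{\mathbb P^{m-1}}\int_{\{x\in B_1:\ \ell(x,e)\text{ good}\}}e^{\epsilon|u|^2/K'}\,dx\,de\leq C,
\end{align*}
where the last step integrates first along the lines of direction $e$. Summing over the charts, we get $\int_Xe^{\epsilon|u|^2/K'}\nu\leq C$. Hence $\|u\|_{L^{2m}}\leq C\sqrt{K'}$, which implies $K'\leq CK$.
\end{proof}

By (\ref{basic}), the lemma applies to $u=\varphi-c$ with $K=1+|c|$, where $c=c(a)$. Since $\Omega_a\leq C(\Omega_0+\omega+\cE(\varphi))$, we obtain the following.

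\begin{corollary}\label{moments}
For all $a\in\cA$ and $w\in\ft$,
\begin{gather}
\|\varphi-c\|_{W^{1,2}}^2+\int_X(\tr_{\Omega_0}\Omega_a)\,\nu\leq C(1+|c|),\label{mass}\\
\log\int_Xe^{-\langle w,\varphi\rangle}\nu\leq-\langle w,c\rangle+C|w|^2(1+|c|)+C.\label{Laplace}
\end{gather}
\end{corollary}

Next we estimate the volume density $D=\omega^m/\nu$.

\begin{lemma}\label{volume}
For $0<s<1$ there is a constant $C_s$ such that $\int_XD^s\,\nu\leq C_s(1+|c|)^{ms}$ for all $a\in\cA$.
\end{lemma}
\begin{proof}
Let $Z=\int_XD^s\nu$, $\sigma=D^s\nu/Z$, $H=\Ent(\sigma)$ and $K=1+|c|$. Solve $\kappa_v^m=\mathsf V\sigma$ with $\sup v=0$, and put $\Theta_j=\kappa^{m-1-j}\wedge\kappa_v^j$. By (\ref{Jensen}) with $u=-\epsilon v$,
\begin{align*}
\sum_{j=0}^{m-1}\int_X\cE(v)\wedge\Theta_j=\int_Xv\,(\kappa^m-\kappa_v^m)\leq-\mathsf V\int_Xv\,\sigma\leq C(1+H).
\end{align*}
Let $U=(1+|\varphi|^2)^{1/2}$ and $I_j=\int_XU\kappa\wedge\Theta_j$. Since $\cE(U)\leq\cE(\varphi)$, inequality (\ref{basic}) gives $\int_X\cE(U)\wedge\Theta_j\leq CI_j$. For $j\leq m-2$, integration by parts and the Cauchy--Schwarz inequality then give
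\begin{align*}
I_{j+1}-I_j=\int_XU\,\ddb v\wedge\Theta_j\leq C\sqrt{I_j(1+H)} .
\end{align*}
As $I_0\leq CK$ by (\ref{mass}), we get $I_{m-1}\leq C(K+H)$. So $\int_X\omega\wedge\kappa_v^{m-1}\leq C(K+H)$ by (\ref{basic}). The arithmetic--geometric mean inequality bounds this integral from below by a constant multiple of $\int_X(\omega^m/\sigma)^{1/m}\sigma$. By Jensen's inequality,
\begin{align*}
\int_X(\log D)\,\sigma-H=\int_X\log(\omega^m/\sigma)\,\sigma\leq m\log(K+H)+C.
\end{align*}
Therefore
\[
\log Z=s\int_X(\log D)\,\sigma-H\leq ms\log(K+H)-(1-s)H+C\leq ms\log K+C_s.\qedhere
\]
\end{proof}

\subsection{Coercivity}

\begin{proposition}\label{coercive}
Let $\cA'\subset\cA$ be a subset such that $\int_Xe^{-\langle w,\varphi\rangle}\nu$ is uniformly bounded for $a\in\cA'$ and $w$ in a neighborhood of $z$. Then there are $C,\epsilon>0$ such that
\begin{align*}
\cM(a)\leq Ce^{-\epsilon|c(a)|}\qquad\text{for all }a\in\cA'.
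\end{align*}
If $z\in\Int\cB_q$, we can take $\cA'=\cA$.
\end{proposition}
\begin{proof}
Let $w=\epsilon_1c/(1+|c|)$ with $\epsilon_1$ small. By (\ref{Laplace}), $\int_Xe^{-\langle w,\varphi\rangle}\nu\leq Ce^{-\epsilon_1|c|/2}$. Fix $p>1$ close to $1$ and $s>0$ close to $0$, independently of $a$, so that $pz=(1-s)w'+sw$ with $w'$ in the given neighborhood. H\"older's inequality gives $\int_Xe^{-p\langle z,\varphi\rangle}\nu\leq Ce^{-s\epsilon_1|c|/2}$. The exponent $p'$ conjugate to $2p$ is less than $2$. So by Lemma \ref{volume},
\begin{align*}
\cM(a)\leq\|D^{1/2}\|_{L^{p'}}\|e^{-\langle z,\varphi\rangle/2}\|_{L^{2p}}\leq C(1+|c|)^{m/2}e^{-s\epsilon_1|c|/(4p)}.
\end{align*}
The last claim follows from Lemma \ref{indep} and (\ref{omega}).
\end{proof}

In examples, the next lemma reduces the condition $z\in\Int\cB_q$ to a single inequality.

\begin{lemma}\label{ray}
Suppose that $z=\int_XF_0\wedge\Theta$ for a closed, strictly positive $(m-1,m-1)$-form $\Theta$, and that $pz\in\cB_q$ for some $p>0$. Then $sz\in\Int\cB_q$ for $0<s<p$.
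\end{lemma}
\begin{proof}
By Lemma \ref{inv} and Poincar\'e duality, each $w$ near $z$ equals $\int_XF_0\wedge\Theta'$ for a closed form $\Theta'$ with $\Theta/2\leq\Theta'\leq2\Theta$. The equality in (\ref{basic}) and the Poincar\'e inequality give
\begin{align*}
\langle w,c\rangle\geq\frac14\int_X\cE(\varphi)\wedge\Theta-C\|\varphi-c\|_{L^2}-C\geq-C.
\end{align*}
Hence $\langle w,c\rangle\geq\epsilon|c|-C$ for $w$ in a smaller neighborhood of $z$. By (\ref{Laplace}), $sw\in\cB_q$ for all these $w$ when $s>0$ is small. This proves the claim for small $s$, and convexity gives the rest.
\end{proof}

\section{Convergence of the Pluriclosed Flow}

Let $a_t$ be a solution of (\ref{flow}) with any initial value in $\cA$. Put $\beta=(da)^{2,0}$ and $h=G_0^{-1}G$. Since $\det h=1$, an upper bound for $\tr h$ makes $G$ uniformly equivalent to $G_0$. From now on the constants may depend on the initial value.

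\subsection{Long time existence}
Write $\kappa=\langle z,F_0\rangle-\ddb\psi_0$ and $\psi=\langle z,\varphi\rangle+\psi_0$.

\begin{lemma}\label{Schwarz}
There is a constant $C_1$ such that $W=\log\tr h-C_1\psi$ satisfies $\Box W\leq C_1|z|^2$.
\end{lemma}
\begin{proof}
For any two Hermitian metrics on a holomorphic vector bundle, one has the standard inequality
\begin{align*}
\Delta\log\tr h\geq\frac{\tr\big(h\,(i\tr_\Omega R^{G_0}-i\tr_\Omega R^G)\big)}{\tr h}.
\end{align*}
So Theorem \ref{known}(1) gives $\Box\log\tr h\leq|\tr_\Omega R^{G_0}|_{G_0}$.

We claim that the $2$-form $R^{G_0}$ is horizontal. Choose holomorphic coordinates $(x,y)$ in which $\TT$ acts by translations in $y$. In the coordinate frame of $\mathcal Q$, the matrices of $G_0$ and of the Dolbeault operator do not depend on $y$. The latter has no $d\overline y$ component, because $\iota_{\partial_{\overline y}}\partial\Omega_0=-\partial\iota_{\partial_{\overline y}}\Omega_0$ is a combination of the forms $\partial\theta_0^j=0$. So the Chern connection matrix is pulled back from the $x$ variables, which proves the claim. Hence
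\begin{align*}
\Box\log\tr h\leq C_1\tr_\omega\kappa .
\end{align*}
On the other hand, $\partial_t\varphi=\tr_\omega F-z$ by (\ref{V}). So $\Box\psi=\tr_\omega\kappa-|z|^2$ by (\ref{eta}), and the lemma follows.
\end{proof}

\begin{corollary}\label{LTE}
The solution exists for all $t\geq0$.
\end{corollary}
\begin{proof}
By Proposition \ref{mono}(1), $|\partial_t\varphi|\leq|V|\leq C$. By Lemma \ref{Schwarz} and the maximum principle, $\log\tr h\leq C(1+t)$. Now apply Theorem \ref{known}(2).
\end{proof}

\subsection{Uniform estimates}

\begin{theorem}\label{uniform}
If $c(a_t)$ is bounded on $[0,\infty)$, then $\varphi$ and $\tr h$ are bounded on $X\times[0,\infty)$.
\end{theorem}
\begin{proof}
All constants in this proof are independent of $t$, and the $L^p$ norms are taken with respect to $\nu$. By (\ref{Laplace}), $e^{|\varphi|}$ is bounded in $L^p$ for each finite $p$. Together with Lemma \ref{volume} and the monotonicity of $\cM$, this gives
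\begin{align}\label{mu}
\|\mu_t/\nu\|_{L^{3/2}}\leq C,\qquad\mu_t(X)\geq C^{-1}.
\end{align}

\emph{Step 1. There is $p>0$ such that $\int_Xe^{pW}\mu_t\leq C$.}
Let $N=1+\tr_{\Omega_0}\Omega+|\beta|_{g_0}$. If $Z_j$ is a unitary frame for $g_0$, then (\ref{G}) gives
\begin{align*}
\tr h=\tr_{\Omega_0}\Omega+\tr_\Omega\Omega_0+\sum_j|\iota_{Z_j}\beta|_g^2 .
\end{align*}
We have $\tr_\Omega\Omega_0\leq CN^{n-1}/D$ and $|\iota_{Z_j}\beta|_{g_0}^2\leq(\tr_{\Omega_0}\Omega)|\iota_{Z_j}\beta|_g^2$. Also $|d\varphi|_{g_0}\leq C|da|_{g_0}\leq CN$, since $-d\varphi$ is the contraction of $da$ with the fundamental fields. Therefore
\begin{align}\label{compare}
C^{-1}\big(N+|d\varphi|_{g_0}\big)\leq\tr h\leq CN^{n+1}(1+D^{-1}).
\end{align}
Now consider $da=\langle d\varphi\wedge\eta_0\rangle+\langle\varphi,F_0\rangle+db$. By (\ref{mass}), the form $(da)^{1,1}$ and the first two terms on the right are bounded in $L^1$. Hence so is $(db)^{1,1}$. We have $\db(db)^{2,0}=-\partial(db)^{1,1}$, and $X$ has no holomorphic $2$-forms. Thus
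\begin{align}\label{CZ}
(db)^{2,0}=-(\db^*\db)^{-1}\db^*\partial\,(db)^{1,1},
\end{align}
with adjoints taken with respect to $\kappa$. This operator has order zero, so it is of weak type $(1,1)$. It follows that $\int_XN^{1/2}\nu\leq C$. Take $p=1/(16(n+1))$. By (\ref{compare}),
\begin{align*}
\int_Xe^{pW}\mu_t\leq C\int_XN^{1/16}\,(1+D^{1/2})\,e^{C|\varphi|}\,\nu\leq C,
\end{align*}
where we used H\"older's inequality with exponents $8$, $3/2$, $24/5$ and Lemma \ref{volume}.

\emph{Step 2. A pointwise bound in terms of distance.}
Let $\tau\geq1$ be a number to be chosen, and let $t\geq\tau$. Constants which depend on $\tau$ are written $C_\tau$. Put $u=P_{t-\tau,t}(e^{pW})$. By Step 1 and Proposition \ref{mono}(1),(2), we have $\int_Xu\,\mu_t\leq C_\tau$. So $u\leq C_\tau$ on a closed set $S$ with $\mu_t(S)\geq\frac12\mu_t(X)$. By (\ref{mu}), $\nu(S)\geq C^{-1}$, with $C$ independent of $\tau$.

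By Lemma \ref{Schwarz}, $W(\cdot,t)\leq P_{t-\tau,t}W+C\tau$. We apply Proposition \ref{mono}(4) to $e^{pW}$, with $y$ the point of $S$ nearest to $x$, and get
\begin{align}\label{pointwise}
W(x,t)\leq C_\tau+\frac{d_t(x,S)^2}{2p\tau}.
\end{align}

\emph{Step 3. The distance has Gaussian tails.}
By smoothing on $M$ and averaging over $\TT$, choose a smooth function $r$ on $X$ with $|r-d_t(\cdot,S)|\leq1$ and $|dr|_{g_t}\leq2$. Then $\cE(r)\leq2\omega$. Let $r_0=\int_Xr\,\nu$. By (\ref{basic}), Lemma \ref{Gauss} applies to the map $(\varphi-c,r-r_0)$, so $\int_Xe^{\epsilon(r-r_0)^2}\nu\leq C$. Since $|r|\leq1$ on $S$ and $\nu(S)\geq C^{-1}$, we get $|r_0|\leq C$. Thus, after decreasing $\epsilon$,
\begin{align}\label{tail}
\int_Xe^{\epsilon\,d_t(\cdot,S)^2}\,\nu\leq C,
\end{align}
where $\epsilon$ and $C$ are independent of $\tau$.

\emph{Step 4. Conclusion.}
Fix $\tau\geq1$ with $\tau\geq4m/(p\epsilon)$. By (\ref{pointwise}) and (\ref{tail}), $e^W$ is bounded in $L^{8m}$. So $\tr h=e^We^{C_1\psi}$ is bounded in $L^{4m}$. By (\ref{compare}) and the inequality $|dr|_{g_0}^2\leq4\tr_{\Omega_0}\Omega$, both $d\varphi$ and $dr$ are bounded in $L^{4m}$ for the fixed metric $g_0$. The averages of $\varphi$ and $r$ are bounded, and $X$ has real dimension $2m$. By the Sobolev embedding, $\varphi$ and $r$ are bounded. Returning to (\ref{pointwise}), we see that $W$ is bounded above, and hence so is $\tr h$. The interval $[0,\tau]$ is covered by Corollary \ref{LTE}.
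\end{proof}

\begin{corollary}\label{converge}
If $c(a_t)$ is bounded, then $\Omega_{a_t}$ converges smoothly to a BHE metric $\Omega_{a_\infty}$ with $a_\infty\in\cA$.
\end{corollary}
\begin{proof}
By Theorems \ref{uniform} and \ref{known}, the metrics are uniformly equivalent to $\Omega_0$ and bounded in $C^\infty$. Then $\varphi$ is bounded in $C^\infty$ by (\ref{eta}), and so is $db$ by (\ref{CZ}). Since $b_1(X)=0$, the forms $a_t$ are bounded in $C^\infty$ modulo exact forms. In particular $\cM$ is bounded, so $\int_0^\infty\int_X|V|^2\mu\,dt<\infty$. Hence there are times $t_j\to\infty$ such that, after adding exact forms, $a_{t_j}$ converges smoothly to some $a_\infty\in\cA$ with $V(a_\infty)=0$.

Let $a_t^s$ be the solution with initial value $(1-s)a_\infty+sa_{t_j}$. By Proposition \ref{mono}(3), we have $|\partial_sa_t^s+du_t^s|\leq\epsilon_j$ for all $s$ and $t$, where $\epsilon_j\to0$. Since $a_t^0=a_\infty$, the vectors $c(a_t^s)$ are bounded uniformly in $s$, $t$ and $j$. For a smooth $(n-1,n-1)$-form $\chi$ on $M$, Stokes' theorem and (\ref{mass}) give
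\begin{align*}
\Big|\partial_s\int_M\Omega_{a_t^s}\wedge\chi\Big|=\Big|\int_M(\partial_sa_t^s+du_t^s)\wedge d\chi\Big|\leq C_\chi\epsilon_j\int_X(\tr_{\Omega_0}\Omega_{a_t^s})^{1/2}\nu\leq C_\chi\epsilon_j .
\end{align*}
Integrating in $s$, we find that $|\int_M(\Omega_{a_t}-\Omega_{a_\infty})\wedge\chi|\leq C_\chi\epsilon_j$ for all $t\geq t_j$. So the flow converges weakly, and by the uniform bounds it converges smoothly.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $a_t$ be the solution with initial value $0$. It exists for all time by Corollary \ref{LTE}. By Propositions \ref{mono} and \ref{coercive},
\begin{align*}
0<\cM(0)\leq\cM(a_t)\leq Ce^{-\epsilon|c(a_t)|}.
\end{align*}
So $c(a_t)$ is bounded, and Corollary \ref{converge} applies.

(2) Take the BHE metric as the reference metric $\Omega_0$, so that $V(0)=0$. We first show that $\cM(a)\leq\cM(0)$ for all $a\in\cA$. Let $a_t^s$ be the solution with initial value $sa$, so that $a_t^0=0$. By Proposition \ref{mono}(3) there is a constant $B$, depending on $a$, with $|\partial_sa_t^s+du_t^s|\leq B$ and $|\varphi_t^s|\leq B$. By Lemma \ref{volume}, $\cM(a_t^s)$ is bounded uniformly in $s$ and $t$. Therefore
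\begin{align*}
\int_0^\infty\int_0^1\int_X|V|^2\mu\,ds\,dt<\infty .
\end{align*}
By monotonicity and (\ref{IBP}), for every $t$ we have
\begin{align*}
\cM(a)-\cM(0)\leq\cM(a_t^1)-\cM(a_t^0)\leq\frac B2\int_0^1\int_X|V|\,\mu\,ds .
\end{align*}
The right side tends to zero along a sequence of times, which proves the claim.

Now let $\varphi\in\cP_q$ and $Z=\int_Xe^{-\langle z,\varphi\rangle}\nu$. Solve $\kappa_v^m=\mathsf Ve^{-\langle z,\varphi\rangle}\nu/Z$. The form $\kappa_v-\langle z,F_0\rangle$ is exact. So by (\ref{omega}) there is $a\in\cA$ with vertical part $\varphi+z$ and with $\omega\geq\kappa_v$. Then
\begin{align*}
\cM(0)\geq\cM(a)\geq e^{-|z|^2/2}(\mathsf VZ)^{1/2}.
\end{align*}
Thus $Z$ is bounded on $\cP_q$, that is, $z\in\cB_q$.
\end{proof}

\begin{remark}\label{symmetry}
Suppose that a compact group of automorphisms commutes with $\TT$ and preserves $\Omega_0$. Then it preserves the solution starting at $0$. In the proof of part (1) we can therefore apply Proposition \ref{coercive} to the invariant elements of $\cA$. So for this initial metric it is enough to bound $\int_Xe^{-\langle w,\varphi\rangle}\nu$ for $w$ near $z$ and invariant $\varphi\in\cP_q$.
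\end{remark}

\section{Applications}

\subsection{The del Pezzo case}
Let $X$ be a smooth del Pezzo surface and let $A$ be as in (\ref{Acond}). Let $M_A$ be the principal $T^2$-bundle whose Chern classes form a basis of the lattice $H^2(X,\mathbb Z)\cap\operatorname{span}(c_1,A)$. This lattice is primitive, so $M_A$ is simply connected. Choose the basis $e_1,e_2$ of $\ft$ in which $[F_0]=2\pi(c_1e_1+Ae_2)$. Declare it orthonormal and set $Ie_1=e_2$. A connection with curvature of type $(1,1)$ then makes $M_A$ a complex manifold which satisfies the standing assumption, with $z=e_1$.

Since $c_1^2+A^2=0$, the $\partial\db$-lemma gives a solution $\omega$ of the last equation in (\ref{split}), and we can make it positive by adding a K\"ahler form. So $M_A$ has invariant pluriclosed metrics. Their fiber metrics are multiples of $q$, and the condition $z\in\Int\cB_q$ does not change when $q$ is rescaled.

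For a K\"ahler form $\kappa_v$, write
\begin{align*}
\|u\|_0^2=\frac1{\mathsf V}\int_X\cE(u)\wedge\kappa,\qquad\|u\|_1^2=\frac1{\mathsf V}\int_X\cE(u)\wedge\kappa_v .
\end{align*}
Zhang \cite{Zhang} proved that the algebraic threshold $\delta(X)$ equals the analytic one. That is, for $0<\delta'<\delta(X)$, the integral $\int_Xe^{-\delta'(v-E(v))}\nu$ is bounded independently of $v$, where $E(v)=\frac1{3\mathsf V}\int_Xv\,(\kappa^2+\kappa\wedge\kappa_v+\kappa_v^2)$. By (\ref{Jensen}), this gives
\begin{align}\label{Zhang}
\Ent(\kappa_v^2/\mathsf V)\geq\delta'\Big(\frac13\|v\|_0^2+\frac23\|v\|_1^2\Big)-C.
\end{align}

\begin{proposition}\label{deltacrit}
Suppose that the classes $\lambda c_1\pm A$ are nef and that, for some $\tau\in(0,1)$,
\begin{align}\label{delta}
\delta(X)>\max\Big\{\frac3{4(1-\tau)},\ \frac{3\big(\tau^2+\lambda^2(1-\tau)^2\big)}{2\tau}\Big\}.
\end{align}
Then $z\in\Int\cB_q$.
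\end{proposition}
\begin{proof}
After increasing $\lambda$ slightly, we can choose K\"ahler forms $\chi_\pm\in2\pi(\lambda c_1\pm A)$. Put $\kappa=(\chi_++\chi_-)/(2\lambda)$ and $\chi=(\chi_+-\chi_-)/2$, so that $-\lambda\kappa\leq\chi\leq\lambda\kappa$. By Lemma \ref{indep} we may take $F_0=\kappa e_1+\chi e_2$.

Let $\varphi\in\cP_q$ and let $\sigma$ be a volume form of mass one. Solve $\kappa_v^2=\mathsf V\sigma$ and put $\Theta=\tau\kappa+(1-\tau)\kappa_v$. Then
\begin{align*}
\kappa\wedge\Theta=\kappa_v^2-\ddb v\wedge(\kappa_v+\tau\kappa),\qquad\chi\wedge\Theta=\chi\wedge\kappa+(1-\tau)\,\ddb v\wedge\chi .
\end{align*}
Since $\int_X\chi\wedge\kappa=0$, the Poincar\'e inequality gives $|\int_X\varphi^2\chi\wedge\kappa|\leq C\|\varphi\|_0$, where $\varphi^1,\varphi^2$ are the components of $\varphi$. We wedge the inequality defining $\cP_q$ with $\Theta$, integrate by parts and use the Cauchy--Schwarz inequality. This gives
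\begin{align*}
\frac\tau2\|\varphi\|_0^2+\frac{1-\tau}2\|\varphi\|_1^2&\leq\frac1{\mathsf V}\int_X(\varphi^1\kappa+\varphi^2\chi)\wedge\Theta\\
&\leq\int_X\varphi^1\sigma+\|\varphi\|_1\|v\|_1+\|\varphi\|_0\Big(\sqrt{\tau^2+\lambda^2(1-\tau)^2}\,\|v\|_0+C\Big).
\end{align*}
Choose $B$ and $\delta'$ such that $B$ exceeds the right side of (\ref{delta}) and $B<\delta'<\delta(X)$. Completing the squares in $\|\varphi\|_0$ and $\|\varphi\|_1$ and using (\ref{Zhang}), we get
\begin{align*}
-\int_X\varphi^1\sigma\leq B\Big(\frac13\|v\|_0^2+\frac23\|v\|_1^2\Big)+C\leq\frac B{\delta'}\Ent(\sigma)+C.
\end{align*}
Let $p=\delta'/B>1$ and take $\sigma$ proportional to $e^{-p\varphi^1}\nu$. The equality case of (\ref{Jensen}) gives $\int_Xe^{-p\varphi^1}\nu\leq C$, so $pz\in\cB_q$. Since $z=\mathsf V^{-1}\int_XF_0\wedge\kappa$, Lemma \ref{ray} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dP}]
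By \cite[Chapter 2]{Calabi}, we have $\delta(X)\geq15/7$ if $d=1$ and $\delta(X)\geq9/5$ if $d=2$. The cone of curves of $X$ is generated by the lines. For a line $\ell$, the class $\ell-c_1/d$ is orthogonal to $c_1$ and has square $-1-1/d$. So $(A\cdot\ell)^2\leq d+1$ by the Hodge index theorem. Hence in both cases of the theorem we can take $\lambda=\sqrt2$. For $\tau=0.58$, both numbers on the right side of (\ref{delta}) are less than $1.79$. Proposition \ref{deltacrit} and Theorem \ref{main} now give the convergence. If $d=2$ and $A$ is a root, then $A\cdot\ell$ is an integer, so $|A\cdot\ell|\leq1$. Thus the hypothesis holds for all $A$ near a root.

The topology is determined as in \cite{GGP}. The intersection form of $X$ is unimodular, and the lattice of Chern classes is primitive and contains $c_1$. The Leray spectral sequence then shows that $M_A$ is spin, has torsion-free cohomology and has $b_2=8-d$, and that $H^4(X,\mathbb Z)$ pulls back to zero. So the cubic form and the first Pontryagin class vanish, as does the Euler characteristic. By Wall's classification \cite{Wall}, $M_A$ is diffeomorphic to $(8-d)(S^2\times S^4)\,\#\,(9-d)(S^3\times S^3)$.
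\end{proof}

\begin{remark}
These metrics are not Bismut-flat, since a compact simply connected Bismut-flat manifold is a Lie group and has $b_2=0$. By (\ref{V}), the form $\omega_K=e^{-f}\omega$ is K\"ahler, with Ricci form $F^1$ and scalar curvature $\mathrm{Scal}=2e^f$, and the form $F^2$ is primitive. So (\ref{split}) becomes
\begin{align*}
\ddb\,\mathrm{Scal}\wedge\omega_K=F^1\wedge F^1+F^2\wedge F^2,\qquad\mathrm{Scal}>0.
\end{align*}
This is the sixth order equation of \cite{ABLS,ALL}. It therefore has solutions on every del Pezzo surface of degree one or two.
\end{remark}

\subsection{Branched covers of Lie groups}
Let $\mathsf T\subset\mathsf G$ be the maximal torus with $Y=\mathsf G/\mathsf T$. A section defining $D_j$ is a function $s_j:\mathsf G\to\mathbb C$ which transforms under $\mathsf T$ by a character $\chi_j$. The cover in Theorem \ref{cover} is
\begin{align*}
M=\{(x,y)\in\mathsf G\times\mathbb C^r:\ y_j^{m_j}=s_j(x)\text{ for all }j\}.
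\end{align*}
It is smooth and connected, and we give it the complex structure for which $M\to\mathsf G$ is holomorphic. The compact abelian group $\widetilde{\mathsf T}=\{(t,\zeta)\in\mathsf T\times(S^1)^r:\zeta_j^{m_j}=\chi_j(t)\}$ acts on $M$ with finite stabilizers and orbit space $Y$. Let $\TT$ be its identity component, let $X=M/\TT$, and let $\pi:X\to Y$ be the induced finite map. Then $c_1(X)=\gamma\,\pi^*c_1(Y)$, and the curvature class of $M$ is the pullback of that of $\mathsf G$. So both $\mathsf G$ and $M$ satisfy the standing assumption, and $z_X=\gamma z_Y$.

\begin{proof}[Proof of Theorem \ref{cover}]
The bi-invariant metric on $\mathsf G$ is pluriclosed and Bismut-flat, and hence BHE. Let $q$ be its fiber metric. By Theorem \ref{main}(2), $z_Y\in\cB_q(Y)$. The equation $V=0$ says that $e^{-f}\omega^{m-1}$ is closed and $\tr_\omega F=z_Y$. So Lemma \ref{ray} applies with $\Theta$ a multiple of $e^{-f}\omega^{m-1}$, and gives
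\begin{align}\label{flag}
sz_Y\in\Int\cB_q(Y)\qquad\text{for }0<s<1.
\end{align}

On $M$, let $\Omega_0$ be the pullback of the bi-invariant Hermitian form plus a $\widetilde{\mathsf T}$-invariant K\"ahler form on $X$. This is a $\widetilde{\mathsf T}$-invariant pluriclosed metric with fiber metric $q$. Define $\cP_q(Y)$ using the $\mathsf G$-invariant curvature form $F_0$, and $\cP_q(X)$ using $\pi^*F_0$.

Let $\varphi\in\cP_q(X)$ be $\widetilde{\mathsf T}$-invariant. Pushing forward by $\pi$, we see that $\varphi$ descends to a continuous $W^{1,2}$ function on $Y$, which satisfies the inequality defining $\cP_q(Y)$ in the sense of currents. Convolve $\varphi$ and $b$ with a smooth approximate identity on $\mathsf G$. The results are smooth, since $\mathsf G$ acts transitively on $Y$. They satisfy the same inequality, since $F_0$ is invariant and $\cE$ is convex. So $\varphi$ is a uniform limit of elements of $\cP_q(Y)$.

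By (\ref{gamma}) we can choose $p$ with $\max_jm_j<p<1/\gamma$. The density of $\pi_*\nu$ on $Y$ is at most $C\prod_j|s_j|^{-2+2/m_j}$, which lies in $L^{p/(p-1)}$. Hence
\begin{align*}
\int_Xe^{-\langle w,\varphi\rangle}\nu\leq C\Big(\int_Ye^{-\langle pw,\varphi\rangle}\nu_Y\Big)^{1/p}.
\end{align*}
By (\ref{flag}) with $s=p\gamma$, the right side is uniformly bounded for $w$ near $z_X$. By Remark \ref{symmetry}, the flow starting at $\Omega_0$ converges to a BHE metric.
\end{proof}

Finally, Theorem \ref{main}(2) gives an obstruction even when $X$ has no holomorphic vector fields.

\begin{example}\label{unstable}
Let $\mathsf G=SU(2)\times SU(2)$ with factors of equal size, so that $Y=\mathbb P^1\times\mathbb P^1$, with coordinates $(x_1,x_2)$. We scale $q$ so that the components of $F_0$ are the round forms of area $2\pi$ on the two factors. Let $l\geq3$ be odd and let $\phi$ be a general rational function of degree three. Let $M$ be the cover of $\mathsf G$ branched to order $l$ along $\{x_1=0\}$ and to order $2$ along $\{x_1=\phi(x_2)\}$. Here $\widetilde{\mathsf T}$ is connected, $X$ is a Fano orbifold with finite automorphism group, and $z=(\frac12+\frac1l,\frac12)$. Consider
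\begin{align*}
\varphi^1=\frac t2+C+\min\big\{0,\max\{\log|x_1|^2,-t\}\big\},\qquad\varphi^2=0.
\end{align*}
On the first factor, $\frac12\int\cE(\varphi)=\pi t\leq\int\langle\varphi,F_0\rangle$ for a constant $C$ independent of $t$. On a curve, this integral inequality is equivalent to the inequality defining $\cP_q$. So after smoothing the corners we have $\varphi\in\cP_q$. On the other hand,
\begin{align*}
\int_Xe^{-\langle z,\varphi\rangle}\nu\geq C^{-1}\exp\Big(\Big(\frac{z^1}2-\frac1l\Big)t\Big)\longrightarrow\infty\qquad\text{as }t\to\infty .
\end{align*}
Hence $M$ has no invariant BHE metric. On $\mathsf G$ itself we have $z=(2,2)\in\cB_q$, and the same functions show that $w^1\leq2$ for all $w\in\cB_q$. So $S^3\times S^3$ belongs to the boundary case of Theorem \ref{main}.
\end{example}

\end{document}
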